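# Well-posedness of sweeping processes driven by fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study differential equations with multiplicative fractional noise, reflected in a moving convex or prox-regular set. If the noise is nowhere tangent to the boundary, we prove existence, path-by-path uniqueness and stability, in every dimension and for every Hurst index $H>1/4$. This extends the theorem of Falkowski and Słomiński from boxes to general sets, and proves Gassiat's conjecture that non-degenerate fractional noise restores uniqueness. Two counterexamples show that both randomness and non-degeneracy are needed. In a planar convex set, uniqueness can fail for an elliptic equation whose driver is Hölder of every order below 1. For degenerate coefficients, Tanaka's uniqueness theorem fails for every $H>1/2$.

## 1. Introduction

Let $B$ be an $m$-dimensional fractional Brownian motion (fBm) with Hurst index $H$, and let $D_t\subset\mathbb R^d$, $t\in[0,1]$, be nonempty closed sets. We consider

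$$dX_t=b(t,X_t)\,dt+\sigma(t,X_t)\,dB_t+dK_t,\qquad X_t\in D_t. \tag{1}$$

Here $K$ has finite variation and pushes along inward normals when $X_t\in\partial D_t$. Throughout, $b$ and $\sigma$ are smooth and bounded with all their derivatives.

### Previous results

* For $H=1/2$, Itô calculus gives pathwise uniqueness in convex domains (Tanaka [21]), in more general domains [17, 19], and in moving prox-regular sets [7, 14].
* For $H>1/2$, Falkowski and Słomiński [12] proved well-posedness in moving boxes, for every driver of finite $p$-variation with $p<2$. This also yields uniqueness in smooth domains; see [15, §1]. They believed that their method could not reach general convex or prox-regular sets unless $\sigma$ depends only on time.
* For $H>1/3$, existence in general domains is due to Aida [1, 2], and in moving convex sets to Castaing, Marie and Raynaud de Fitte [8]. The latter single out uniqueness beyond boxes as a challenge.
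* For $H<1/2$, uniqueness was known in dimension one when $H>1/3$ [11, 3], and for additive noise [8, 16].
* Gassiat [15] showed that for $H<1/2$ uniqueness can fail almost surely in a half-plane. At the end of his §2 he conjectured that non-degeneracy of the vector fields restores it.

To my knowledge, uniqueness for general elliptic $\sigma$ was open in a half-plane when $H<1/2$, and in general convex sets for every $H\ne1/2$.

### Results

For $x\in D_t$, let $N_t(x)$ be the set of unit vectors $\mathbf n$ such that, for some $r>0$, the open ball of radius $r$ centred at $x-r\mathbf n$ misses $D_t$. We assume that there are $L,\rho,\beta>0$ with the following properties.

* **(A)** $\langle x-y,\mathbf n\rangle\le L|x-y|^2$ for all $x,y\in D_t$ and $\mathbf n\in N_t(x)$.
* **(B)** For each $s$ and $x\in D_s$ there is a unit vector $e$ with $\langle e,\mathbf n\rangle\ge\beta$ whenever $\mathbf n\in N_t(y)$, $|t-s|\le\rho$ and $|y-x|\le\rho$.
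* **(C)** The Hausdorff distance between $D_s$ and $D_t$ is at most $L|t-s|^H$.
* **(ND)** $|\sigma(t,x)^{\mathsf T}\mathbf n|\ge\beta$ for all $\mathbf n\in N_t(x)$.

For a fixed domain, (A) and (B) are the standard conditions of [19]. They hold for half-spaces, orthants and bounded $C^2$ domains.

They also hold for every family of compact convex sets with nonempty interiors that satisfies (C). Indeed, locally in time these sets contain a common ball of fixed radius, and $e$ can be taken to point to its centre.

Condition (ND) is weaker than uniform ellipticity.

**Theorem 1.** *Let $H\in(1/4,1)$, let $\mathbf B$ be the canonical rough path above $B$, and assume (A), (B), (C) and (ND). Almost surely, the following hold.*

1. *For every $s\in[0,1]$ and $x\in D_s$, equation (1) has exactly one solution $X^{s,x}$ on $[s,1]$ starting from $x$. Uniqueness is among all solutions, adapted or not.*
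2. *For every $R$ there is a finite $k\ge1$ such that $\sup_t|X^{s,x}_t-X^{s,x'}_t|\le k|x-x'|^{1/k}$ for all $s$ and all $x,x'\in D_s$ of norm at most $R$.*
3. *If rough paths $\mathbf w^k$ converge to $\mathbf B$ and $x_k\to x$, then any solutions driven by $\mathbf w^k$ from $(s,x_k)$ converge uniformly to $X^{s,x}$. So does the catching-up scheme of §2.*

In particular, $X^{s,x}$ is adapted to the completed filtration of $B$, and Wong–Zakai approximations converge to it in probability. The range $H>1/4$ is the full range in which the canonical lift of multidimensional fBm exists [9].

**Theorem 2.** *There is a compact convex set $E\subset\mathbb R^2$ with $C^1$ boundary for which the following hold.*

*(a) There are a smooth uniformly elliptic $\sigma$ and a deterministic driver in $\bigcap_{\alpha<1}C^\alpha([0,1];\mathbb R^3)$ such that the reflected Young equation in $E$ has two solutions from the same point.*

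*(b) For each $H\in(1/2,1)$ there are smooth $b,\sigma$ such that (1), in the fixed convex set $[0,\infty)\times E$ and with scalar $B$, has two adapted solutions from the same point on a suitable filtered space. They differ almost surely and have different laws.*

Part (a) confirms the belief in [12]: there is no deterministic uniqueness theorem in general convex sets for any $p>1$. Part (b) and [15] show that (ND) cannot be dropped from Theorem 1 for any $H\ne1/2$. We do not treat jumps or sets with empty interior, which [12] allows for boxes.

### Idea of the proof

Reflection hardly increases the distance between two solutions. During an excursion from the boundary, the logarithm of this distance changes by at most a multiple of the oscillation of $B$.

The contact times should have dimension $H$, like the record times of fBm [4, 6]. There should therefore be about $h^{-H}$ excursions of length $h$, each costing $h^H$. A bounded cost per dyadic scale is just enough for an Osgood-type argument.

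The problem is thus critical. Losing the factor $\sqrt{\log(1/h)}$ from Lévy's modulus in this count would be fatal. Lemma 5 removes this factor, and Proposition 6 gives the required count.

## 2. Solutions and compactness

Write $w_{s,t}=w_t-w_s$. Fix $\alpha$ with $\max(1/4,H/2)<\alpha<H$, taking $\alpha>1/2$ if $H>1/2$. Put $\gamma=\min(2\alpha,1)$, so that $\gamma>H$. Let $\Omega_\alpha$ be the Polish space of geometric $\alpha$-Hölder rough paths. It contains $\mathbf B$ almost surely.

The letter $C$ denotes deterministic constants. The letter $\Gamma$ denotes finite constants that may depend on the driver or the sample point, but never on the intervals, trees, solutions or indices involved. Both may change from line to line.

We use the following standard facts [13, Chapters 10–11]. For $\mathbf w\in\Omega_\alpha$, the equation $dx=b\,dt+\sigma\,d\mathbf w$ generates a flow of smooth diffeomorphisms $\varphi_{s,t}$, with inverses $\psi_{s,t}$. These maps and their spatial derivatives are jointly continuous in $(\mathbf w,s,t,x)$. The Euler estimate for the flow and its Jacobian gives

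$$\|\varphi_{s,t}-\mathrm{id}-\sigma(s,\cdot)w_{s,t}\|_{C^1_b}\le\Gamma|t-s|^\gamma, \tag{2}$$

with $\Gamma$ bounded on bounded subsets of $\Omega_\alpha$.

A **solution** from $(s,x)$ is a continuous pair $(X,K)$ on $[s,1]$ such that:

* $X_s=x$ and $X_t\in D_t$;
* $K_s=0$, $K$ has finite variation, and $dK=\mathbf n\,d|K|$ with $\mathbf n_t\in N_t(X_t)$ for $|K|$-a.e. $t$;
* for $s\le u\le t\le1$,

$$\psi_{u,t}(X_t)=X_u+\int_u^tD\psi_{u,r}(X_r)\,dK_r. \tag{3}$$

Formula (3) is the Doss–Sussmann form of (1). It is equivalent to the usual Young or rough equation driven by $\mathbf w$ paired with $(t,K)$. For smooth $w$ this is the chain rule, and for fixed $K$ both formulations have unique solutions that depend continuously on $\mathbf w$. We extend solutions as constants to the left of $s$.

The set $N_t(x)$ is empty at interior points. It is nonempty at boundary points: project exterior points converging to $x$ onto $D_t$, and pass to the limit in (A).

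The **catching-up scheme** uses the times $t_i=(s+i/N)\wedge1$. It follows the flow on $[t_i,t_{i+1})$, and at time $t_{i+1}$ it jumps to a nearest point of $D_{t_{i+1}}$, chosen in a Borel way. Its $K$ is the sum of the jumps. Each jump is along a normal at its endpoint.

**Lemma 3.** *Assume (A), (B), (C).*

*(a) Uniformly for $\mathbf w$ in a bounded set, every solution satisfies*

$$|X_t-X_u|+|K|(u,t]\le\Gamma|t-u|^\alpha. \tag{4}$$

*For large $N$ the scheme satisfies (4) with $|t-u|+1/N$ in place of $|t-u|$.*

*(b) Let $(\mathbf w^k,s_k,x_k)\to(\mathbf w,s,x)$. Let $X^k$ be corresponding solutions, or schemes with $N_k\to\infty$. Then a subsequence converges uniformly to a solution driven by $\mathbf w$ from $(s,x)$.*

*Proof.* (a) We adapt Saisho's argument [19]. It suffices to treat short intervals $[u,t]$, with grid endpoints in the case of the scheme. Let $\varepsilon=\Gamma|t-u|^\alpha$ bound the $C^1_b$ distance of $\varphi$ and $\psi$ from the identity, and the displacement of the sets, within $[u,t]$. Put

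$$Y_r=\psi_{u,r}(X_r),\qquad M_r=\sup_{[u,r]}|Y-X_u|.$$

Then $dY=A\mathbf n\,d|K|$ with $|A-I|\le\varepsilon$. At a jump, $A$ is the average of $D\psi$ along the jump.

Suppose that $M_r\le\rho/2$ and $\varepsilon$ is small. Taking the scalar product with the vector in (B) gives $|K|(u,r]\le2M_r/\beta$. For $|K|$-a.e. $v\le r$, apply (A) with a point of $D_v$ within $\varepsilon$ of $X_u$. This gives

$$\langle Y_v-X_u,A_v\mathbf n_v\rangle\le L(M_r+2\varepsilon)^2+2\varepsilon+\varepsilon M_r.$$

We have $d|Y-X_u|^2\le2\langle Y-X_u,dY\rangle$, also at jumps. Hence $M_r\le C_1(M_r^2+\varepsilon)$.

Thus $M_r\le\min(\rho/2,1/(2C_1))$ implies $M_r\le2C_1\varepsilon$. The function $M$ starts at 0 and its jumps are $O(\varepsilon)$. For small $\varepsilon$ it therefore stays below $2C_1\varepsilon$. This proves (a).

(b) By (a) and Arzelà–Ascoli, along a subsequence $(X^k,K^k,|K^k|)$ converges uniformly to a continuous triple $(X,K,\ell)$. The constraint and (3) pass to the limit, since the variations are bounded.

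Write $dK=v\,d\ell$. For $y\in\mathbb Q^d$ and $d_r=\operatorname{dist}(y,D_r)$, condition (A) gives the inequality of measures

$$\langle X^k_r-y,dK^k_r\rangle\le\big(L(|X_r^k-y|+d_r)^2+d_r\big)\,d|K^k|_r.$$

Pass to the limit and use the density of $\mathbb Q^d$. For $\ell$-a.e. $r$ we get $\langle X_r-y,v_r\rangle\le L|X_r-y|^2$ for all $y\in D_r$. So $v_r/|v_r|\in N_r(X_r)$ whenever $v_r\ne0$. ∎

By a **realisation** we mean a filtered space carrying a two-sided Brownian motion $W$, with $(W_r)_{r\le t}$ measurable for $\mathcal F_t$ and later increments independent of $\mathcal F_t$, on which

$$B_t=c_H\int_{-\infty}^t\big((t-r)^{H-1/2}-(-r)_+^{H-1/2}\big)\,dW_r.$$

This is the Mandelbrot–Van Ness representation. It shows that, for a constant $c>0$,

$$\text{given }\mathcal F_t,\quad h^{-H}B_{t,t+h}\text{ is Gaussian with covariance }cI. \tag{5}$$

**Lemma 4.** *Assume (A), (B), (C). For any sequence of initial conditions $(s_q,x_q)$, some realisation carries adapted solutions $X^q$ from all of them. The point $x_q$ may be a continuous function of $B|_{[0,s_q]}$.*

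*Proof.* The schemes $X^{q,N}$ are adapted. By Lemma 3(a), the laws of

$$\big(W,\ \mathbf B,\ (X^{q,N}_t)_{q\ge1,\ t\in\mathbb Q\cap[s_q,1]}\big)$$

are tight. Take a convergent subsequence and apply Skorokhod's representation theorem. By Lemma 3(b), the limiting values are those of solutions $X^q$ driven by the limiting $\mathbf B$.

The increments of $W$ after time $t$ are independent of the values of $W$ and of all the schemes up to time $t$. This independence survives weak limits. So the filtration generated by $W$ and the $X^q$ gives a realisation. ∎

## 3. An inequality for fBm on trees

A dyadic interval of level $j\ge0$ is an interval $[i2^{-j},(i+1)2^{-j}]\subset[0,1]$. A **tree** is a finite set of dyadic intervals closed under taking parents. Put

$$\delta_j=2^{-jH},\qquad\|T\|=\sum_{J\in T}|J|^H,\qquad\operatorname{Osc}(T)=\sum_{J\in T}\operatorname{osc}(B,J),$$

where $\operatorname{osc}(B,J)=\sup_{s,t\in J}|B_{s,t}|$.

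**Lemma 5.** *There are a deterministic $C_0=C_0(H,m)$ and an almost surely finite $\Gamma$ such that, simultaneously for all trees,*

$$\operatorname{Osc}(T)\le C_0\|T\|+\Gamma.$$

*Proof.* Let $G_J$ be $|J|^{-H}$ times the difference between $B$ and its linear interpolation on $J$. Put $\zeta_J=\sup_J|G_J|$.

*Step 1: one level.* For a set $S$ of intervals of the same level,

$$F_S:=\Big(\sum_{J\in S}\zeta_J^2\Big)^{1/2}=\sup\Big\{\sum_{J\in S}\langle a_J,G_J(t_J)\rangle:\ t_J\in J,\ \sum|a_J|^2\le1\Big\}.$$

Each $G_J(t)$ equals $|J|^{-H}\int B\,d\mu$ for a signed measure $\mu$ on $J$ that has total variation at most 2 and annihilates affine functions. In each coordinate, the covariance of two such variables is

$$-\tfrac12|J|^{-2H}\iint|u-v|^{2H}\,d\mu(u)\,d\mu'(v).$$

By Taylor's formula this is $O((1+k)^{2H-4})$ when the intervals are $k$ places apart. This bound is summable in $k$, so the Gaussian variables in the supremum have variance at most $C$.

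By scaling, $\mathbb EF_S\le C\sqrt{\#S}$. The Borell–TIS inequality gives $\mathbb P(F_S>\mathbb EF_S+r)\le e^{-r^2/(2C)}$. Hence there is $C_1$ such that

$$\mathbb P(F_S^2>C_1M)\le8^{-M}\qquad\text{whenever }M\ge\#S.$$

*Step 2: all trees.* The number of trees with $M$ elements is a Catalan number, so it is at most $4^M$. (This count plays the same role in tree-sparse recovery [5].) Each such tree has at most $M$ nonempty levels.

Let $T_j$ be the part of $T$ at level $j$. By Borel–Cantelli, almost surely $F_{T_j}^2\le C_1\#T+\Gamma$ for all $T$ and $j$. Apply this to $T$ truncated at level $j$, multiply by $\delta_j$, and sum over $j$. We obtain

$$\sum_{J\in T}|J|^H\zeta_J^2\le\sum_j\delta_j\Big(C_1\sum_{i\le j}\#T_i+\Gamma\Big)\le C\|T\|+\Gamma. \tag{6}$$

*Step 3: oscillations.* Let $B_J$ be the increment of $B$ over $J$. Then $\operatorname{osc}(B,J)\le|B_J|+2|J|^H\zeta_J$. If $A$ is the parent of $J$, then $|B_J|\le\frac12|B_A|+|A|^H\zeta_A$.

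Let $J^k$ be the $k$-th ancestor of $J$, with $J^0=J$. Iterating gives

$$\operatorname{osc}(B,J)\le|J|\,|B_1|+2\sum_k2^{-k}|J^k|^H\zeta_{J^k}.$$

Put $\eta=2^{(1-H)/2}>1$. Since $\zeta\le\eta^k+\eta^{-k}\zeta^2$ and $2^{-k}|J^k|^H=\eta^{-2k}|J|^H$,

$$2^{-k}|J^k|^H\zeta_{J^k}\le\eta^{-k}\big(|J|^H+2^{-k}|J^k|^H\zeta_{J^k}^2\big).$$

Each $A\in T$ equals $J^k$ for at most $2^k$ intervals $J$. By (6), the sum of the last display over $J\in T$ and $k$ is at most $C\|T\|+\Gamma$. Finally, $|J|\,|B_1|\le|J|^H$ for all but finitely many dyadic intervals. ∎

## 4. Counting visits to the boundary

Assume the hypotheses of Theorem 1. Let $X^q$, $q\ge1$, be adapted solutions from $(s_q,x_q)$ on a realisation. Call a dyadic interval $J$ a **contact interval** of $X^q$ if

$$\operatorname{dist}(X^q_r,\partial D_r)<|J|^H\quad\text{for some }r\in J\cap[s_q,1].$$

For a closed interval $U\subset[0,1]$, let $T^q_n(U)$ be the set of contact intervals of level at most $n$ that meet $U$. This set is a tree.

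**Proposition 6.** *Almost surely, for all $q,n\ge1$ and all $U$, the tree $T=T^q_n(U)$ satisfies*

$$\|T\|+\operatorname{Osc}(T)\le\Gamma\big(1+|U|^\alpha(n+\log q)\big).$$

*Proof.* Put $\lambda=20C_0$ and drop the index $q$. For $J=[t-h,t]$ with $t<1$, let $J^+=[t,t+h]$.

*Step 1: an outward increment forces a push.* Let $J$ be a contact interval. Choose $r\in J\cap[s_q,1]$ and $z\in\partial D_r$ with $|X_r-z|<h^H$, and choose $\mathbf n\in N_r(z)$. By (ND), some signed coordinate vector $e\in\mathbb R^m$ satisfies

$$\langle\sigma(r,z)^{\mathsf T}\mathbf n,e\rangle\ge\beta/\sqrt m.$$

Let $e_J$ be the first $e$, in a fixed order, for which such a triple $(r,z,\mathbf n)$ exists, and use a corresponding triple below. For each $e$, the existence of a triple is an open condition on the path $X$ up to time $t$. So the contact event and $e_J$ are $\mathcal F_t$-measurable.

The next estimates hold for $h\le h_0$, where $h_0>0$ depends on $\mathbf B$ but not on $q$. By (2), (3) and $\gamma>H$,

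$$|X_{t+h}-z-\sigma(r,z)B_{r,t+h}|\le3h^H+2|K|(J\cup J^+).$$

By (C), some $y\in D_r$ lies within $2Lh^H$ of $X_{t+h}$. By (4), $|y-z|\le\Gamma h^\alpha$. Since $2\alpha>H$, condition (A) gives $\langle z-y,\mathbf n\rangle\le h^H$. Together these estimates give

$$-\langle\mathbf n,\sigma(r,z)B_{r,t+h}\rangle\le(2L+4)h^H+2|K|(J\cup J^+). \tag{7}$$

Let $Q_J\in\mathcal F_t$ be the event that $J$ is a contact interval and $\operatorname{osc}(B,J)\le\lambda h^H$. Let

$$P_J=Q_J\cap\{|B_{t,t+h}+\Lambda h^He_J|\le h^H\},$$

where the constant $\Lambda$ is defined by $\Lambda\beta/\sqrt m=(1+\lambda)\|\sigma\|_\infty+2L+6$. Then (7) shows that

$$|K|(J\cup J^+)\ge h^H\quad\text{on }P_J,\text{ provided }h\le h_0. \tag{8}$$

*Step 2: concentration.* Work on $Q_J$ and use (5). If the conditional mean of $h^{-H}B_{t,t+h}$ has norm greater than $\lambda$, then $|B_{t,t+h}|>\lambda h^H$ with conditional probability at least $1/2$. Otherwise $P_J$ has conditional probability at least some deterministic $p>0$. Therefore

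$$V_J=2\cdot\mathbf 1_{Q_J}\mathbf 1\{|B_{t,t+h}|>\lambda h^H\}+p^{-1}\mathbf 1_{P_J}$$

satisfies $\mathbb E[V_J\mid\mathcal F_t]\ge\mathbf 1_{Q_J}$. It is $\mathcal F_{t+h}$-measurable and bounded by $M=2+1/p$. Since $e^{-x}\le1-x/2$ on $[0,1]$,

$$\mathbb E\Big[\exp\frac{\mathbf 1_{Q_J}-2V_J}{2M}\ \Big|\ \mathcal F_t\Big]\le1.$$

Let $S$ be a block of consecutive intervals of level $j$, not containing the last one. Successive conditioning gives

$$\mathbb P\Big(\sum_{J\in S}(\mathbf 1_{Q_J}-2V_J)>2My\Big)\le e^{-y}.$$

There are at most $4^j$ blocks of level $j$. Take $y=2j+2\log q+a$, sum over $S,j,q$, and let $a\to\infty$. We find that almost surely, for all $S,j,q$,

$$\sum_{J\in S}\mathbf 1_{Q_J}\le2\sum_{J\in S}V_J+4M(j+\log q)+\Gamma. \tag{9}$$

*Step 3: absorption.* A level with $2^{-j}>|U|$ contains at most two intervals meeting $U$. There are finitely many levels with $2^{-j}>h_0$. Together, these levels contribute at most $\Gamma$ to $\|T\|$.

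At any other level, apply (9) to the block of intervals meeting $U$, leaving out the last interval of $[0,1]$. A contact interval for which $Q_J$ fails has $\delta_j\le\lambda^{-1}\operatorname{osc}(B,J)$. The sets $J\cup J^+$ overlap at most twice and lie in an interval of length at most $4|U|$. So (8) and (4) give $\delta_j\sum_S\mathbf 1_{P_J}\le\Gamma|U|^\alpha$. Hence

$$\delta_j\#T_j\le\frac1\lambda\sum_{J\in T_j}\operatorname{osc}(B,J)+\frac4\lambda\sum_{J\in T_j,\ J^+\subset[0,1]}\operatorname{osc}(B,J^+)+\Gamma|U|^\alpha+\Gamma\delta_j(1+j+\log q).$$

The set $T'=T\cup\{J^+\subset[0,1]:J\in T\}$ is a tree, because the parent of $J^+$ is either the parent of $J$ or its right neighbour. Also $\|T'\|\le2\|T\|$. Sum over the levels and apply Lemma 5 to $T'$. Since $\sum_{2^{-j}\le|U|}\delta_j\le C|U|^\alpha$, we get

$$\|T\|\le\frac{10C_0}\lambda\|T\|+\Gamma\big(1+|U|^\alpha(n+\log q)\big).$$

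The first coefficient is $1/2$, so this bounds $\|T\|$. Lemma 5 then bounds $\operatorname{Osc}(T)$. ∎

## 5. Stability and proof of Theorem 1

The next estimate uses the contact intervals of only one of the two solutions. For this reason the other need not be adapted. We use Lévy's modulus: almost surely, $\operatorname{osc}(B,J)\le\Gamma\sqrt j\,\delta_j$ for all $J$ of level $j\ge1$.

**Proposition 7.** *Almost surely there is $\tau_0\in(0,1)$ with the following property. Let $U\subset[s_q,1]$ be a closed interval with left endpoint $a$ and $|U|\le\tau_0$. Let $X'$ be any solution on $U$. If $n\ge1$ and*

$$|X^q_a-X'_a|\le\delta_{2n},\qquad\max_U|X^q-X'|\ge\delta_n,$$

*then $T=T^q_{2n}(U)$ satisfies $n\le\Gamma\big(\sqrt n+\|T\|+\operatorname{Osc}(T)\big)$.*

*Proof.* Put $X=X^q$, $\Delta=X-X'$ and $\kappa=|K|+|K'|$. For $J$ meeting $U$, let

$$\varepsilon_J=\sup\{\|D\varphi_{u,v}-I\|_\infty:\ u\le v\text{ in }J\cap U\}.$$

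By (2), $\varepsilon_J\le\Gamma(\operatorname{osc}(B,J)+|J|^H)$. Choose $\tau_0$ so that always $\varepsilon_J\le\frac14H\log2$.

*Step 1: one interval.* Let $[u,v]\subset J\cap U$, and suppose that $|\Delta|\le\delta$ on $[u,v]$. Put $Z_r=\psi_{u,r}(X_r)-\psi_{u,r}(X'_r)$. Then $|\Delta_r-Z_r|\le\varepsilon_J|Z_r|$ and $\|D\psi_{u,r}-I\|_\infty\le2\varepsilon_J$. By (A),

$$\langle Z_r,D\psi_{u,r}(X_r)\mathbf n_r\rangle\le L|\Delta_r|^2+3\varepsilon_J|Z_r|\le C(\delta+\varepsilon_J)|Z_r|.$$

The symmetric bound holds for $X'$. So (3) gives $d|Z|^2\le C(\delta+\varepsilon_J)|Z|\,d\kappa$. Integrate $d(|Z|^2+\eta)^{1/2}$ and let $\eta\downarrow0$. This yields

$$|\Delta_v|\le e^{\varepsilon_J}\big(|\Delta_u|+C(\delta+\varepsilon_J)\kappa[u,v]\big). \tag{10}$$

*Step 2: one crossing.* For $n\le k\le2n$, let $t_k$ be the first time in $U$ at which $|\Delta|=\delta_k$. Fix $n\le k<2n$ and put $I_k=[t_{k+1},t_k]$.

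Starting from $[0,1]$, repeatedly bisect every interval that belongs to $T$ and has level less than $k$. The resulting pieces $J$ that overlap $I_k$ are of two kinds.

* $J\notin T$. Then $J$ is not a contact interval, so $\operatorname{dist}(X_r,\partial D_r)\ge|J|^H\ge\delta_k$ on $J\cap U$. Since $|\Delta|<\delta_k$ before $t_k$, neither solution touches the boundary in $J\cap[t_{k+1},t_k)$. Hence $\kappa(J\cap I_k)=0$.
* $J\in T$ and $J$ has level $k$. Then $\delta_k+\varepsilon_J\le\Gamma\sqrt n\,\delta_k$ by Lévy's modulus.

Let $E_k$ be the sum of $\varepsilon_J$ over these pieces. Applying (10) successively on the sets $J\cap I_k$ gives

$$\delta_k\le e^{E_k}\big(2^{-H}\delta_k+\Gamma\sqrt n\,\delta_k\,\kappa(I_k)\big).$$

It follows that $H\log2\le E_k+\Gamma\sqrt n\,\kappa(I_k)$.

*Step 3: summation.* At most two of the pieces are not contained in $I_k$. They contribute at most $\frac12H\log2$ to $E_k$. The remaining pieces are distinct for different $k$, and each is a child of an element of $T$. Summing over the $n$ values of $k$ gives

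$$\tfrac12nH\log2\le\Gamma\big(\|T\|+\operatorname{Osc}(T)\big)+\Gamma\sqrt n\,\kappa(U).$$

Finally, $\kappa(U)\le\Gamma$ by (4). ∎

**Proof of Theorem 1.** Solutions exist by Lemma 3(b). For uniqueness we compare arbitrary solutions with a net of adapted ones, in the spirit of [10, 20].

For each $n\ge1$ and each $s\in2^{-8n}\mathbb Z\cap[0,1]$, choose a maximal $2^{-8n}$-separated subset of $D_s\cap\{|x|\le n+L\}$. This gives at most $2^{Cn}$ initial conditions at stage $n$. Enumerate all stages in order, so that $\log q\le Cn$ at stage $n$. Take the solutions $X^q$ of Lemma 4, and fix a sample point at which Propositions 6 and 7 hold.

Let $a\in[0,1]$ and $x\in D_a$ with $|x|\le n$. By (C) and (4), some $q$ of stage $n$ has $s_q\le a$ and

$$|X^q_a-x|\le\Gamma2^{-8n\alpha}\le\tfrac12\delta_{2n},$$

provided $n\ge n_0$. Here $n_0$ does not depend on $(a,x)$.

Let $X'$ be any solution from $(a,x')$ with $|x'-x|\le\frac12\delta_{2n}$. Let $U=[a,(a+\tau)\wedge1]$ with $\tau\le\tau_0$. If $\max_U|X^q-X'|\ge\delta_n$, then Propositions 6 and 7 give

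$$n\le\Gamma(\sqrt n+\tau^\alpha n).$$

Fix $\tau$ with $\Gamma\tau^\alpha\le1/2$ and enlarge $n_0$. The inequality is then false for $n\ge n_0$.

Consequently, whenever $n\ge\max(n_0,|x|)$ and $|x-x'|\le\frac12\delta_{2n}$, any two solutions from $(a,x)$ and $(a,x')$ stay within $2\delta_n$ of each other on $U$.

Taking $x=x'$ and $n\to\infty$ gives uniqueness of $X$ on $U$, and (3) then determines $K$. For $x\ne x'$, taking the largest admissible $n$ gives a local $\frac12$-Hölder bound on $U$. Since $\tau$ does not depend on $(a,x)$, at most $\lceil1/\tau\rceil$ iterations, together with (4), prove assertions 1 and 2 on our realisation.

These assertions concern $\mathbf B$ alone. By Lemma 3(b), the set of $(\mathbf w,s,X)$ such that $X$ is a solution is closed. The set of $\mathbf w$ for which 1 or 2 fails is therefore analytic, hence universally measurable. We have shown that it is null for the law of $\mathbf B$. So 1 and 2 hold on every probability space carrying $B$.

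Assertion 3 follows from uniqueness and Lemma 3(b). ∎

## 6. Proof of Theorem 2

As in [15], the second solution arises from infinitely many small amplifications near time 0. The mechanism here is different. Two solutions slide along a sharply curved boundary, which rotates their difference almost without loss, and the rotation resonates with the driver.

Identify $\mathbb R^2$ with $\mathbb C$. Let $R(u)=e^{-1/u}$ on $(0,\pi]$, extended $\pi$-periodically. The curve

$$g(\theta)=\int_0^\theta R(u)e^{iu}\,du,\qquad0\le\theta\le2\pi,$$

is closed. It bounds a compact convex set $E$ with $C^1$ boundary, whose inward normal at $g(\theta)$ is $ie^{i\theta}$.

Let $t$ be small and $\theta\in[t/3,t]$. For $x\in E$ put $Z=e^{-i\theta}(x-g(\theta))$. Then $\operatorname{Im}Z\ge0$ by convexity. The radius of curvature is at least $e^{-6/t}$ for angles in $[t/6,2t]$. Hence, if $x\in\partial E$ and $|Z|\le e^{-7/t}$, then

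$$x=g(\theta+\epsilon),\qquad|\epsilon|\le e^{7/t}|Z|,\qquad\operatorname{Im}Z\le e^{7/t}|Z|^2. \tag{11}$$

### An instability lemma

Let $\alpha\in(1/2,1)$, and let $\mu,\theta$ be real functions on $[0,1]$. Assume that:

* $\mu$ and $g(\theta)$ belong to $C^\alpha[0,1]$;
* $t/3\le\theta_t\le t$;
* the $\alpha$-Hölder norm of $\theta$ on $[t,1]$ is at most $e^{\Gamma/t}$.

With $p_t=e^{-8/t}$, consider the reflected Young equation in $E$

$$dX=d\,g(\theta)+i\,\overline{(X-g(\theta))}\,d\mu-ip_te^{i\theta}\,dt+dK. \tag{12}$$

One solution from 0 is $X=g(\theta)$, with $dK=ip_te^{i\theta}dt$.

**Lemma 8.** *Suppose that $dl=\sin(2\theta)\,d\mu$ on $(0,1]$ and that $t\,l_t\to-\infty$ as $t\downarrow0$. Let $a_se^{-l_s}\to1$ as $s\downarrow0$. For small $s$, let $x_s$ be the point of $\partial E$ near $g(\theta_s)$ with $\operatorname{Re}\big(e^{-i\theta_s}(x_s-g(\theta_s))\big)=a_s$. Then there is $t_0>0$ such that, for all $s\in(0,t_0)$, every solution of (12) from $(s,x_s)$ satisfies*

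$$|X_{t_0}-g(\theta_{t_0})|\ge\tfrac14e^{l_{t_0}}.$$

*Proof.* Put $Z=e^{-i\theta}(X-g(\theta))=\xi+i\nu$, and write $dK=ie^{i(\theta+\epsilon)}dk$ with $k=|K|$. The chain rule gives

$$dZ=-iZ\,d\theta+ie^{-2i\theta}\bar Z\,d\mu+i(e^{i\epsilon}dk-p_t\,dt).$$

Let $\Phi$ be the real-linear resolvent of the homogeneous part. Then

$$Z_r=\Phi_{u,r}Z_u+\int_u^r\Phi_{t,r}\big[i(e^{i\epsilon_t}dk_t-p_t\,dt)\big]. \tag{13}$$

Fix $c\in(1/\alpha,2)$. We advance from $s$ in steps $[u,v]$, where

$$\lambda=e^{l_u},\qquad h=\lambda^c,\qquad v=u+h.$$

Write $p=p_u$, and let $\Theta$ denote any factor of the form $e^{\Gamma/u}$. All $o(\cdot)$ terms refer to $u\to0$ and are uniform in $s$. By hypothesis, $\Theta\lambda^\eta\to0$ for every $\eta>0$. Therefore

$$\Theta h^\alpha=o(p\lambda),\qquad\Theta\lambda^2=o(ph),\qquad\Theta h^{2\alpha}=o(h),\qquad h=o(\lambda). \tag{14}$$

Within a step, $p_t=(1+o(1))p$, and Young's estimates give

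$$|\Phi_{t,r}-I|+|l_r-l_u|\le\Theta h^\alpha,\qquad\operatorname{Re}(\Phi_{u,v}1)=e^{l_v-l_u}+O(\Theta h^{2\alpha}). \tag{15}$$

For the second estimate, note that both sides equal $1+\sin(2\theta_u)\mu_{u,v}+O(\Theta h^{2\alpha})$.

We prove by induction that, at the start $u\le t_0$ of each step,

$$\lambda/2\le\xi_u\le2\lambda,\qquad0\le\nu_u\le h.$$

At $u=s$ this follows from (11) and (14).

*The normal component.* As long as $|Z|\le4\lambda$, (11) shows that $|\epsilon|\le4e^{7/u}\lambda$ and $\nu=o(ph)$ whenever $X\in\partial E$. The imaginary part of (13) reads

$$\nu_r=\nu_u+(1+o(1))\,k[u,r]-p(r-u)+o(ph). \tag{16}$$

Evaluate this at the last boundary visit in $[u,r]$, if there is one. This gives $k[u,r]\le2ph$. By (13), $Z_r=Z_u+o(\lambda)$, so the restriction $|Z|\le4\lambda$ holds throughout the step.

If the step contains no boundary visit, (16) gives $\nu_v\le h(1-p/2)$. Otherwise, comparing (16) at $v$ and at the last visit gives $\nu_v\le o(ph)$. The next step has length $he^{c(l_v-l_u)}\ge h(1-p/2)$. So the bound on $\nu$ propagates.

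*The tangential component.* By (14) and (15), the real part of (13) gives

$$\xi_v=e^{l_v-l_u}\xi_u+O\big(\Theta h^{2\alpha}\lambda+\Theta h^{1+\alpha}+e^{7/u}\lambda ph\big)=e^{l_v-l_u}\xi_u+o(\lambda h).$$

Thus $e^{-l}\xi$ changes by at most $h$ in a step of length $h$. It starts near 1, so it stays in $[1/2,2]$ if $t_0$ is small. This closes the induction.

Step lengths are bounded below on $[s,t_0]$, so some step contains $t_0$. On that step $Z_{t_0}=Z_u+o(\lambda)$ and $e^{l_{t_0}}=(1+o(1))\lambda$, which proves the claim. ∎

### Proof of (a)

Put

$$\omega_t=e^{1/t},\qquad\theta_t=\tfrac t3(2+\sin\omega_t),\qquad\mu_t=t^{-2}e^{-1/t}\cos\omega_t.$$

Both $\mu$ and $g(\theta)$ are $O(t^{-C}e^{-1/t})$ and have derivatives $O(t^{-C})$. Such functions are Hölder of every order below 1. To see this for an increment over $[s,t]$, interpolate the two bounds if $s\ge t/2$, and use the first bound otherwise.

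We have $\mu'_t=t^{-4}\sin\omega_t+O(1)$. Hence

$$\sin(2\theta_t)\,\mu_t'=\frac{1+4\sin\omega_t-\cos2\omega_t}{3t^3}+O(1/t).$$

The oscillating terms have bounded primitives, by integration by parts. So a primitive satisfies $l_t=-\frac1{6t^2}+O(\log\frac1t)$ as $t\downarrow0$.

Equation (12) can be written as

$$dX=dw+i\bar X\,d\mu+dK,\qquad w=g(\theta)-i\int_0^\cdot\overline{g(\theta)}\,d\mu-i\int_0^\cdot p_te^{i\theta}\,dt.$$

The driver $(w,\mu)$ is Hölder of every order below 1. Cut off the linear coefficient outside $E$. The resulting $\sigma$ contains the identity as a block, so it is uniformly elliptic.

Apply Lemma 8 with $a_s=e^{l_s}$, and let $s\downarrow0$ using Lemma 3(b). The limit is a solution from 0 that differs from $g(\theta)$ at $t_0$. ∎

### Proof of (b)

We now generate the resonant angle from $B$ itself. Choose a smooth $F:\mathbb R\to[1/3,1]$ with $F=1/3$ on $(-\infty,1]$ and $F=1$ on $[2,\infty)$. For a large integer $M$, fixed below, put

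$$\vartheta(t,y)=tF(y/t^M),\qquad G(t,y)=g(\vartheta(t,y)).$$

In $[0,\infty)\times E$, which satisfies (A), (B) and (C), consider the system started from the origin

$$\begin{aligned}dY&=t^4\,dB-dt+dK^1,\\ dX&=\partial_tG\,dt+\partial_yG\,(t^4dB-dt)+i\,\overline{(X-G)}\,dB-ip_te^{i\vartheta}\,dt+dK^2.\end{aligned}$$

Here $G$ and $\vartheta$ are evaluated at $(t,Y_t)$. The derivatives of $\vartheta$ grow at most polynomially in $1/t$, uniformly in $y$, while $g$ and $p$ vanish to infinite order at $0^+$. So, after a cutoff outside $E$, the coefficients are smooth and bounded with all their derivatives.

Skorokhod's formula gives

$$Y_t=\sup_{s\le t}\Big(\int_s^tr^4\,dB_r-(t-s)\Big).$$

Thus $Y$ is $\alpha$-Hölder and $Y_t\le\Gamma t^4$. Since $\partial_yG(t,0)=0$, the equation for $X$ is (12) with $\mu=B$ and $\theta_t=\vartheta(t,Y_t)$. In particular, $(Y,G(\cdot,Y))$ is an adapted solution.

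*The process $Y$ is rarely small.* For $t$ below a random threshold and $0\le h\le t^M$, integration by parts gives $Y_t\ge t^4B_{t-h,t}-2h$. So $Y_t<2t^M$ implies

$$\sup_{h\le t^M}B_{t-h,t}\le4t^{M-4}.$$

By scaling, this event has probability $\mathbb P\big(\max_{[0,1]}B\le4t^{M(1-H)-4}\big)$. Molchan's theorem [18] states that

$$\mathbb P\big(\max_{[0,1]}B\le\varepsilon\big)=\varepsilon^{(1-H)/H+o(1)}\qquad\text{as }\varepsilon\downarrow0.$$

Choose $M$ so that our probability is $O(t^3)$. By Fubini's theorem,

$$\int_0^1t^{-3}\,\mathbf 1\{Y_t<2t^M\}\,dt<\infty\quad\text{almost surely}. \tag{17}$$

*The growth rate.* Put

$$f(t,y)=\sin2\vartheta(t,y)-\sin(2t/3),\qquad\Psi(t,y)=t^{-4}\int_0^yf(t,z)\,dz.$$

We have $|f|\le2t$ and $|\partial_tf|\le C$. Hence $|\Psi(t,Y_t)|\le\Gamma t$ and $|\partial_t\Psi(t,Y_t)|\le\Gamma$. Since $f(t,0)=0$, the chain rule gives

$$\sin(2\theta_t)\,dB_t=\sin(2t/3)\,dB_t+d\Psi(t,Y_t)-\partial_t\Psi(t,Y_t)\,dt+t^{-4}f(t,Y_t)\,dt.$$

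The integrals of the first three terms converge at 0. Moreover, $f(t,Y_t)=\sin2t-\sin(2t/3)$ unless $Y_t<2t^M$. By (17), some primitive $l$ of $\sin(2\theta)\,dB$ satisfies $l_t-l^0_t\to0$ as $t\downarrow0$, where

$$l^0_t=-\int_t^1r^{-4}\big(\sin2r-\sin(2r/3)\big)\,dr\sim-\frac2{3t^2}.$$

So Lemma 8 applies almost surely, with the deterministic choice $a_s=e^{l^0_s}$.

*The second solution.* Put $s_q=1/q$ for large $q$. The point $(Y_{s_q},x_{s_q})$ is a continuous function of $B|_{[0,s_q]}$. Lemma 4 gives adapted solutions $(Y,X^q)$ from these points. By Lemma 8,

$$\liminf_q\ \sup_t|X^q_t-G(t,Y_t)|>0\quad\text{almost surely}. \tag{18}$$

By (4), the laws of $(W,\mathbf B,X^q)$ are tight, with the uniform topology for $X^q$. As in Lemma 4, a subsequential limit gives a realisation with an adapted solution $(Y,X)$ from the origin.

By (18) and the portmanteau theorem, $\mathbb P\big(\sup_t|X_t-G(t,Y_t)|\ge\eta\big)\to1$ as $\eta\downarrow0$. This solution therefore leaves the graph of $G$ almost surely. The solution $(Y,G(\cdot,Y))$, defined on the same space, never does. Hence the two differ almost surely and have different laws. ∎
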